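# Splitting into balls for sets of nearly least perimeter in high dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an inverse theorem for the isoperimetric inequality, with polynomial bounds that do not depend on the dimension. If the perimeter of a set in $\mathbb R^N$ exceeds that of the ball of equal volume by a factor at most $K^{1/N}$, then most of the set is covered by $K^C$ translates of that ball. We obtain corresponding results for small sets on the sphere and in Gauss space.

## I. Introduction

This paper studies the structure of sets which come close to equality in the isoperimetric inequality. Let $\Omega\subset\mathbb R^N$, $N\ge2$, have finite positive volume, let $B$ be a ball with $|B|=|\Omega|$, and write $P$ for the perimeter. We assume that
$$P(\Omega)\le K^{1/N}P(B),\qquad K\ge2. \tag{1.1}$$
A disjoint union of $K$ equal balls satisfies (1.1) with equality. The question is whether, uniformly in $N$, every set satisfying (1.1) concentrates on a bounded number of balls.

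Fusco, Maggi and Pratelli [9] proved that
$$\min_y\Big(\frac{|\Omega\triangle(B+y)|}{|B|}\Big)^2\le C(N)\Big(\frac{P(\Omega)}{P(B)}-1\Big),\tag{1.2}$$
and Figalli, Maggi and Pratelli [8] showed that $C(N)$ may be taken polynomial in $N$. No improvement of this constant can answer our question. Indeed, two distant equal balls force $C(N)\ge(2^{1/N}-1)^{-1}$, so (1.2) gives no information under (1.1) once $K\ge16$.

Stability when the deficit, measured in volume, is a constant factor was studied for the Brunn–Minkowski inequality by Eldan and Klartag [6]. They treat convex bodies, which cannot split. For general sets, the usual non-vanishing arguments of concentration-compactness [15] lose a factor at least exponential in $N$. The closest result in spirit is that of Eldan, Lehec and Shenfeld [7]. They compare near-extremals of the logarithmic Sobolev inequality with Gaussian mixtures, and propose to count the components by an entropy.

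Throughout, $c,C>0$ denote universal constants. Our main result answers the question, which to our knowledge was open even for a fixed large $K$.

**Theorem I.1.** *Assume (1.1) and let $0<\varepsilon\le1/2$. Then there are at most $K^{C/\varepsilon^3}$ translates of $B$ which cover $\Omega$ up to a set of volume $\varepsilon|\Omega|$. In particular,*
$$\sup_y|\Omega\cap(B+y)|\ge K^{-C}|\Omega|.$$

If the ball is allowed to be larger, the power of $K$ is essentially the one given by $K$ equal balls.

**Theorem I.2.** *Assume (1.1) and let $0<\theta\le1/2$. There is a ball $B'$ such that*
$$|B'|\le K^{C/\theta}|\Omega|,\qquad|\Omega\cap B'|\ge cK^{-1-\theta}|\Omega|.$$

On the sphere, the logarithm of the inverse measure takes the place of the dimension.

**Theorem I.3.** *Let $\Omega\subset S^N$ have volume $e^{-t}|S^N|$ with $2\le t\le N$, and let $B$ be a cap of the same volume. Assume that*
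$$P(\Omega)\le(1+\kappa/t)P(B),\qquad\kappa\ge1.\tag{1.3}$$
*For $0<\varepsilon\le1/2$, put $Q=e^{C\kappa/\varepsilon^2}$. Then at most $Q$ caps, each of volume at most $Q|\Omega|$, cover $\Omega$ up to a set of volume $\varepsilon|\Omega|$.*

**Corollary I.4.** *The same statement holds for the standard Gaussian measure and perimeter on $\mathbb R^m$, for all $m\ge1$ and $t\ge3$, with half-spaces in place of caps.*

Dimension-free stability of the Gaussian isoperimetric inequality is due to Mossel and Neeman [17], Eldan [5], and Barchiesi, Brancolini and Julin [2]. These results measure the distance to one half-space, whereas (1.3) allows unions of many. On the discrete cube, Keevash and Long [12] and Keller and Lifshitz [13] describe sets of nearly least edge boundary by unions of subcubes.

The proofs rest on a statement about submanifolds. A bounded $n$-rectifiable set $\Sigma\subset\mathbb R^{n+k}$ of finite positive area $|\Sigma|$ is called *admissible* if:

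- there is a normal field $\mathbf H\in L^2(\Sigma)$ with $\int_\Sigma\operatorname{div}_\Sigma G=\int_\Sigma\mathbf H\cdot G$ for all $C^1$ vector fields $G$;
- there is $c_\Sigma>0$ with $|\Sigma\cap B(x,r)|\ge c_\Sigma r^n$ for $x\in\Sigma$ and $r\le1$.

We write $I(\cdot\,;\cdot)$ for mutual information.

**Localization Theorem I.5.** *Let $\Sigma$ be admissible, with $k\in\{1,2\}$, and let $X$ be uniformly distributed on $\Sigma$. Suppose that $\mathbb E|\mathbf H(X)|^2\le n^2/R^2$. Write $|\Sigma|=M|S^n|R^n$ and $\ell=1+\log_+M$. For each $0<\theta\le1/2$ there is a random point $\Xi\in\mathbb R^{n+k}$, jointly distributed with $X$, such that $I(X;\Xi)\le C\ell$ and*
$$I(X;\Xi)+\frac{\theta n}2\Big(\frac{\mathbb E|X-\Xi|^2}{R^2}-1\Big)\le\log M+C+C\theta\ell.\tag{1.4}$$
*Consequently,*
$$\sup_y\int_\Sigma\exp\Big[-\frac{\theta n}2\Big(\frac{|x-y|^2}{R^2}-1\Big)\Big]\,d\mathcal H^n(x)\ge ce^{-C\theta\ell}|S^n|R^n.\tag{1.5}$$

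For a union of $M$ spheres of radius $R$, one should think of $\Xi$ as the center of the sphere containing $X$. Almgren [1] proved that $|\mathbf H|\le n/R$ implies $|\Sigma|\ge|S^n|R^n$, and (1.5) is a localized version of this bound. We prove Theorem I.5 in Appendix A. Elementary estimates for caps are given in Appendix B.

**Remark I.6.**

1. Distant equal balls show that the bound in Theorem I.1 must grow polynomially in $K$. They also show that the exponent $-1-\theta$ in Theorem I.2 cannot be replaced by one larger than $-1$.
2. We do not obtain the best dependence on $\varepsilon$. The exponent in Theorem I.1 must be at least $c/\varepsilon$, as is seen by dividing a fraction $2\varepsilon$ of the volume among many equal balls.
3. Theorem I.1 fails for general anisotropic perimeters. Let half the sides of a box have length $e^{1/\sqrt N}$ and half have length $e^{-1/\sqrt N}$. For the perimeter whose Wulff shape is the unit cube, the box satisfies (1.1) with $K=2$. Yet it meets each translate of that cube in volume at most $e^{-\sqrt N/2}$.

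## II. Replacement by a set of bounded mean curvature

We work in $\mathbb R^N$ or $S^N$, and caps are also called balls. Put $n=N-1$ and $q=P(B)/|B|$. In both spaces the volume of a ball is a log-concave function of its radius, so the ratio of perimeter to volume decreases with the radius. The isoperimetric inequality therefore gives
$$P(S)\ge q\min\{|S|,|B|\}\quad\text{whenever }|S|\le2|B|.\tag{2.1}$$
On the sphere we have used $2|B|\le|S^N|/2$.

**Lemma II.1.** *For $\Lambda>0$, the functional $P(F)+\Lambda|F\triangle\Omega|$ has a minimizer $F$. If $P(F)>0$, its reduced boundary $\Sigma$ is admissible and $|\mathbf H|\le n/R$, where*
$$\frac{n^2}{R^2}=\begin{cases}\Lambda^2&\text{in }\mathbb R^N,\\ \Lambda^2+n^2&\text{in }S^N\subset\mathbb R^{N+1}.\end{cases}\tag{2.2}$$
*For every ball $D$,*
$$|\Sigma\cap D|\le P(D)+\Lambda|D|.\tag{2.3}$$

*Proof.* Existence follows from local compactness in $BV$ and lower semicontinuity. A minimizer satisfies $P(F)\le P(F')+\Lambda|F\triangle F'|$ for every $F'$. Such sets obey uniform lower density estimates for volume and perimeter at small scales [16, Chapter 21]. As $|F|<\infty$, they are bounded.

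Comparison with the flow of a vector field $G$ bounds the first variation by $\Lambda\int_\Sigma|G\cdot\nu|$. Hence the scalar mean curvature satisfies $|H|\le\Lambda$. We have $\mathbf H=H\nu$ in $\mathbb R^N$ and $\mathbf H=H\nu+nx$ on the sphere, which gives (2.2). Finally, (2.3) follows by comparison with $F\setminus D$, first for almost every radius and then by approximation. ∎

## III. Proof of Theorem I.2

Rescale so that $|\Omega|=K\omega$ and $P(\Omega)\le NK\omega$, where $\omega$ is the volume of the unit ball. Apply Lemma II.1 with $\Lambda=N+1$. Since $\Lambda|\Omega|>P(\Omega)$, the minimizer is not empty, and $|\Sigma|\le NK\omega$. Here $R=n/(n+2)$, so $M\le CK$.

By (1.5) there is a point $y$ such that, with $\psi(x)=\frac n2(|x-y|^2/R^2-1)$,
$$\int_\Sigma e^{-\theta\psi}\ge2\beta N\omega,\qquad\beta=cK^{-C\theta}.$$

We discard the two tails of this integral. By (2.3), $|\Sigma\cap\{\psi\le-s\}|\le3N\omega e^{-s}$ for $s\ge0$. Thus the set $\{\psi\le-T_1\}$ contributes at most $\beta N\omega/2$ if $T_1=C+2\log(1/\beta)$. The set $\{\psi\ge T_2\}$ contributes at most the same amount if $T_2=\theta^{-1}\log(2K/\beta)$. The ball $D=\{\psi<T_2\}$ therefore satisfies
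$$|\Sigma\cap D|\ge\beta e^{-\theta T_1}N\omega\ge c\beta^2N\omega.$$

To pass from area to volume, let $w=e^{-\Lambda\operatorname{dist}(\cdot,D)}$. Compare $F$ with $F\setminus\{w>s\}$ and integrate in $s$. Since $|\nabla w|\le\Lambda w$, the coarea formula gives
$$\int_\Sigma w\le\int_F|\nabla w|+\Lambda\int_{F\cap\Omega}w-\Lambda\int_{F\setminus\Omega}w\le2\Lambda\int_\Omega w.$$
Hence $\int_\Omega w\ge c_1\beta^2\omega$.

Put $T_3=\log(2K/c_1\beta^2)$, and let $B'$ be the $(T_3/\Lambda)$-neighborhood of $D$. The complement of $B'$ contributes at most $c_1\beta^2\omega/2$ to $\int_\Omega w$. It follows that
$$|\Omega\cap B'|\ge cK^{-C\theta}\omega,\qquad|B'|\le e^{2T_2+T_3}\omega\le K^{C/\theta}\omega.$$
Replacing $\theta$ by $\theta/C$ completes the proof. ∎

## IV. Proof of Theorems I.1 and I.3

We treat both spaces together. In $\mathbb R^N$ we take $B$ to be the unit ball and set $t=N$.

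**Proposition IV.1.** *There is a universal $c_0>0$ such that, in either space, (1.3) and $\kappa\le c_0\varepsilon^2t$ imply the following. At most $e^{C\kappa/\varepsilon^2}$ balls, each of volume at most $e^{C\kappa/\varepsilon^2}|\Omega|$, cover $\Omega$ up to a set of volume $\varepsilon|\Omega|/2$.*

*Proof.* **Step 1: replacement.** Put $L=8\kappa/\varepsilon\le t$ and apply Lemma II.1 with $\Lambda=q(1+L/t)$. Let $z=|F\triangle\Omega|/|\Omega|$. Comparison with $\Omega$ gives $z\le1$. Together with (2.1), it then gives
$$1-z+(1+L/t)z\le1+\kappa/t.$$
Thus
$$|F\triangle\Omega|\le\varepsilon|\Omega|/8,\qquad P(B)/2\le|\Sigma|\le2P(B).\tag{4.1}$$

Let $\rho$ be the Euclidean radius of the sphere $\partial B$, so that $P(B)=|S^n|\rho^n$. We have
$$0\le n\log(\rho/R)\le CL.\tag{4.2}$$
In $\mathbb R^N$ this holds because $\rho=1$ and $R=n/(N+L)$. On the sphere it is Lemma B.1(i). Consequently $M\le e^{CL}$, and Theorem I.5 with $\theta=1/2$ provides $\Xi$ with
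$$I(X;\Xi)\le CL,\qquad\mathbb E|X-\Xi|^2\le\rho^2(1+CL/n).\tag{4.3}$$

**Step 2: distance to the center.** In $\mathbb R^N$ put $r(x,\xi)=|x-\xi|$. On the sphere put $r(x,\xi)^2=1-(x\cdot v)_+^2$, where $v=\xi/|\xi|$, or a fixed unit vector if $\xi=0$. In both cases $r\le|x-\xi|$. Define
$$\psi(x,\xi)=\frac n2\Big(\frac{r(x,\xi)^2}{\rho^2}-1\Big).$$
By (4.3), $\mathbb E\psi(X,\Xi)\le CL$.

For $s\ge0$, the set $D=\{\psi(\cdot,\xi)\le-s\}$ is either empty or a ball with $P(D)\le e^{-s}P(B)$ and $|D|\le P(D)/q$. Since $\Lambda\le2q$, (2.3) and (4.1) give $|\Sigma\cap D|\le6e^{-s}|\Sigma|$. Hence $\mathbb Ee^{\psi_-(X,\xi)/2}\le C$ for every fixed $\xi$.

The Gibbs inequality, stated as (E4) in Appendix A, now gives $\mathbb E\psi_-(X,\Xi)\le CL$. Therefore
$$I(X;\Xi)+\mathbb E\psi_+(X,\Xi)\le C_1L.\tag{4.4}$$

**Step 3: covering the boundary.** Put $T=256C_1L/\varepsilon$. Let $\mu$ be the law of $\Xi$, and $\mu_x$ its conditional law given $X=x$. By (4.4), outside a fraction $\varepsilon/128$ of $\Sigma$ we have
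$$\operatorname{KL}(\mu_x\|\mu)+\int\psi_+(x,\xi)\,d\mu_x(\xi)\le T/2.$$
For such $x$, the set $S_x=\{\xi:\psi(x,\xi)\le T\}$ has $\mu_x(S_x)\ge1/2$. Applying data processing to the indicator of $S_x$ gives
$$T/2\ge\tfrac12\log\frac1{\mu(S_x)}-\log2,$$
that is, $\mu(S_x)\ge e^{-T}/4$.

Choose $J=\lceil4e^T\log(128/\varepsilon)\rceil$ independent points $\xi_j$ with law $\mu$, and put $D_j=\{\psi(\cdot,\xi_j)\le T\}$. The expected fraction of $\Sigma$ outside $\bigcup_jD_j$ is at most $\varepsilon/64$. We fix a choice for which this bound holds.

Each $D_j$ is a ball with $|B|\le|D_j|\le e^{CT}|B|$. This is immediate in $\mathbb R^N$. On the sphere it follows from Lemma B.1(ii), since $T\le Cc_0t$.

**Step 4: covering the volume.** Let
$$w=\min\Big\{1,\frac{\varepsilon q}{16}\operatorname{dist}\Big(\cdot,\bigcup_jD_j\Big)\Big\}.$$
Apply (2.1) to the sets $F\cap\{w>s\}$ and integrate in $s$. Using $|F|\le2|\Omega|$ and (4.1), we find
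$$\frac q2\int_Fw\le\int_\Sigma w+\int_F|\nabla w|\le\Big(\frac1{32}+\frac18\Big)\varepsilon q|\Omega|.$$

Let $D_j'$ be the $16/(\varepsilon q)$-neighborhood of $D_j$. Then $|F\setminus\bigcup_jD_j'|\le5\varepsilon|\Omega|/16$. By log-concavity of the volume of balls, $|D_j'|\le e^{16/\varepsilon}|D_j|$. Together with (4.1), this proves the proposition. ∎

*Proof of Theorem I.3.* If $\kappa\le c_0\varepsilon^2t$, apply Proposition IV.1. Otherwise $Q\ge e^t$ for a suitable $C$, and two hemispheres suffice. ∎

*Proof of Theorem I.1.* Put $\kappa=2\log K$, and let $c_2\le c_0$ be a small universal constant.

First suppose that $\kappa\le c_2\varepsilon^2N$. Then (1.3) holds. Proposition IV.1 gives at most $e^T$ balls whose squared radii are at most $1+3T/N$, where $1\le T=C\kappa/\varepsilon^2\le N/49$. It remains to replace them by unit balls.

Consider one of these balls, translated to the origin, and a point $x$ in it. Let $y=\sqrt T\,Z/N$ with $Z$ standard Gaussian. Write $Z=(Z_1,Z')$, where $Z_1$ is the component along $x$. With probability at least $e^{-CT}$,
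$$6\sqrt T\le Z_1\le7\sqrt T,\qquad|Z'|^2\le2N.$$
On this event
$$|x-y|^2\le|x|^2-12|x|T/N+3T/N\le1,$$
as one checks separately for $|x|\ge1/2$ and $|x|<1/2$.

Take $\lceil e^{CT}\log(2/\varepsilon)\rceil$ independent centers $y$ for each of the original balls. The corresponding unit balls miss, on average, at most a fraction $\varepsilon/2$ of the part of $\Omega$ already covered. This proves the theorem in the first case.

Now suppose that $\kappa>c_2\varepsilon^2N$. Apply Lemma II.1 with $\Lambda=2NK^{1/N}/\varepsilon$, so that $|F\triangle\Omega|\le\varepsilon\omega/2$. For $x$ in the support of $\mathbf 1_F$, put $V(r)=|F\cap B(x,r)|$. Comparison with $F\setminus B(x,r)$ and isoperimetry give
$$N\omega^{1/N}V^{1-1/N}\le2V'+\Lambda V.$$
For $r\le r_0=N/(2\Lambda)$, the last term is at most half the left side. Integration gives $V(r_0)\ge\omega(r_0/4)^N$.

A maximal $2r_0$-separated subset of the support thus has at most
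$$2(16/\varepsilon)^NK\le K^{C/\varepsilon^3}$$
points. Since $2r_0\le1$, the unit balls centered at these points cover $F$.

The last assertion of the theorem follows by taking $\varepsilon=1/2$. ∎

*Proof of Corollary I.4.* Let $\gamma$ be the Gaussian measure. By approximation in measure and perimeter, we may assume that $\Omega$ is smooth and bounded, at the cost of doubling $\kappa$ and halving $\varepsilon$. Put
$$\Omega_N=\{x\in S^N:\sqrt N(x_1,\dots,x_m)\in\Omega\}.$$
As $N\to\infty$,
$$\frac{|\Omega_N|}{|S^N|}\to\gamma(\Omega),\qquad\frac{P(\Omega_N)}{\sqrt N|S^N|}\to P_\gamma(\Omega),$$
and the same limits hold for half-spaces. Thus Theorem I.3 applies for large $N$, with parameters $2\kappa$ and $\varepsilon/3$. It gives caps $\{\sqrt Nx\cdot v_j^N\ge s_j^N\}$, $j\le Q$.

Along a subsequence, $s_j^N\to s_j\in[-\infty,\infty]$. Moreover $\sqrt N(x_1,\dots,x_m)$ and the variables $\sqrt Nx\cdot v_j^N$ converge jointly in law to $G$ and $G\cdot u_j+\zeta_j$. Here $G$ has law $\gamma$, the Gaussian vector $\zeta$ is independent of $G$, and each $G\cdot u_j+\zeta_j$ is standard normal.

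The random sets $H_j=\{x:x\cdot u_j\ge s_j-\zeta_j\}$ therefore satisfy
$$\mathbb E\gamma\Big(\Omega\setminus\bigcup_jH_j\Big)\le\frac\varepsilon3\gamma(\Omega),\qquad\mathbb E\sum_j\gamma(H_j)\le Q^2\gamma(\Omega).$$
By Markov's inequality, both bounds hold for some fixed $\zeta$ after multiplication by $3$. We discard any empty $H_j$, and replace any $H_j=\mathbb R^m$ by two half-spaces. ∎

## Appendix A: Proof of the Localization Theorem

Put $d=n+k$. We write $h$ for differential entropy, and $Z,Z_1,Z_2,Z_3$ for independent standard Gaussian vectors in $\mathbb R^d$. We use four standard facts; see [4], and [3] for the conditional form (E2).

- **(E1)** De Bruijn's identity: $\frac d{d\tau}h(X+\sqrt\tau Z)$ is half the Fisher information of $X+\sqrt\tau Z$.
- **(E2)** The entropy power inequality: if $Z$ is independent of $(U,W)$, then
$$e^{2h(U+\sqrt sZ\mid W)/d}\ge e^{2h(U\mid W)/d}+2\pi es.$$
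- **(E3)** If $Z$ is independent of $(A,U)$, then for every function $g$,
$$I(A;A+\sqrt sZ\mid U)\le\frac{\mathbb E|A-g(U)|^2}{2s}.$$
- **(E4)** The Gibbs inequality: $\mathbb E\varphi(X,\Xi)\le I(X;\Xi)+\log\sup_\xi\mathbb Ee^{\varphi(X,\xi)}$.

Inequality (1.5) follows from (1.4) and (E4). For the remaining assertions we scale to $R=1$, and put $a=1/n$ and $b=\theta n$. By Stirling's formula,
$$\ell_0:=\log|\Sigma|-\tfrac n2\log(2\pi ea)\le\log M+C.$$

**Step 1: Fisher information.** We adapt Stam's convolution argument [18] to a singular measure. Let $Y_\tau=X+\sqrt\tau Z$ have density $f_\tau$, and put
$$S=-\nabla\log f_\tau(Y_\tau)=\tau^{-1/2}\mathbb E[Z\mid Y_\tau].$$
Decompose $Z=Z^\top+Z^\perp$ relative to the tangent plane at $X$. For $G\in C_c^1$, Gaussian integration by parts gives
$$\tau^{-1/2}\mathbb E[Z^\top\cdot G(Y_\tau)]=\mathbb E\big[\operatorname{div}_\Sigma G(\cdot+\sqrt\tau Z)(X)\big]=\mathbb E[\mathbf H\cdot G(Y_\tau)].$$
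Hence $S=\mathbb E[\zeta\mid Y_\tau]$, where
$$\zeta=\frac{a\mathbf H+\sqrt\tau Z^\top}{\tau+a}+\frac{Z^\perp}{\sqrt\tau}.$$
Since $\mathbb E|\mathbf H|^2\le n/a$, we have $\mathbb E|\zeta|^2\le n/(\tau+a)+k/\tau$. Therefore
$$\delta(\tau):=\frac n{\tau+a}+\frac k\tau-\mathbb E|S|^2\ge\mathbb E|\zeta-S|^2.\tag{A.1}$$

**Step 2: choice of $\tau$.** Define
$$\Delta(\tau)=\log|\Sigma|+\tfrac k2\log(2\pi e\tau)+\tfrac n2\log(1+\tau/a)-h(Y_\tau).$$
By (E1), $\Delta'=\delta/2\ge0$. Since $h(Y_\tau)\ge\frac d2\log(2\pi e\tau)$, we have $\Delta(\infty)\le\ell_0$.

We claim that $\Delta(0+)\ge0$. At every $x\in\Sigma$ with an approximate tangent plane,
$$\liminf_{\tau\to0}|\Sigma|(2\pi\tau)^{k/2}f_\tau(x+\sqrt\tau z)\ge e^{-|z^\perp|^2/2}.$$
For $\tau\le1$, the density assumption bounds the same expression below by a positive multiple of $e^{-(|z|+1)^2/2}$. The claim follows by applying Fatou's lemma to its logarithm.

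Thus $0\le\Delta\le\ell_0$. We may therefore fix $\tau\in[3a,6a]$ such that
$$\delta=\delta(\tau)\le C\ell/a.\tag{A.2}$$

**Step 3: a first estimate of the center.** Write $Y=Y_\tau$, and put
$$g(y)=y+(\tau+a)\nabla\log f_\tau(y),\qquad A=g(Y).$$
Then $A-(X-a\mathbf H)=(\tau+a)(\zeta-S)+aZ^\perp/\sqrt\tau-2aZ^\perp/\sqrt\tau$. The last two terms sum to $-aZ^\perp/\sqrt\tau$, so (A.1) and (A.2) give
$$\mathbb E|A-(X-a\mathbf H)|^2\le Ca\ell.\tag{A.3}$$

Also $\mathbb E[X\mid Y]=Y-\tau S$, so that
$$\mathbb E[X-A\mid Y]=aS.\tag{A.4}$$
The mean conditional variance of $X$ given $Y$ is $d\tau-\tau^2\mathbb E|S|^2$. It follows that
$$\mathbb E|X-A|^2=1+\frac{ka^2}\tau+(\tau^2-a^2)\delta\le1+Ca\ell.\tag{A.5}$$

Differentiating the Gaussian convolution gives
$$\nabla g(y)=-\frac a\tau\operatorname{Id}+\frac{\tau+a}{\tau^2}\operatorname{Cov}(X\mid Y=y).$$
In particular $\nabla g$ is bounded. Since $\mathbb E\Delta_y\log f_\tau(Y)=-\mathbb E|S|^2$, we obtain
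$$\nabla g\ge-\frac a\tau\operatorname{Id},\qquad\mathbb E\operatorname{tr}\nabla g(Y)=(\tau+a)\delta-\frac{ka}\tau\le C\ell.\tag{A.6}$$

**Step 4: the noisy center carries little information.** Put $s=1/(8b)$ and
$$W=A+\sqrt sZ_1,\qquad U=X+\sqrt aZ_2,\qquad U'=U+\sqrt{\tau-a}\,Z_3.$$
Then $W,X,U,U'$ form a Markov chain, and $(X,U')$ has the law of $(X,Y)$. By (E3) and (A.3),
$$I(A;W\mid X)\le C\theta\ell,\qquad j:=I(X;W\mid U')\le\frac{\mathbb E|A-g(U')|^2}{2s}\le C\theta\ell.\tag{A.7}$$
The differences $I(X;W)-I(U;W)$ and $I(U;W)-I(U';W)$ are nonnegative and sum to $j$.

Since $\Delta$ is nondecreasing and $k\le2$,
$$h(U'\mid W)-h(U\mid W)\le h(Y_\tau)-h(Y_a)+j\le\frac d2\log\frac{\tau+a}{2a}+1+j.$$
Write $h(U\mid W)=\frac d2\log(4\pi ea)+\eta$. By (E2) and convexity in $\eta$, the left side is at least
$$\frac d2\log\Big(1+\frac{\tau-a}{2a}e^{-2\eta/d}\Big)\ge\frac d2\log\frac{\tau+a}{2a}-\frac{\tau-a}{\tau+a}\,\eta.$$
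As $\tau\ge3a$, we conclude that $\eta\ge-2-2j$.

On the other hand, $\Delta(a)\ge0$ gives $h(U)\le\ell_0+\frac d2\log(4\pi ea)$. Hence
$$I(X;W)\le I(U;W)+j\le\ell_0+2+3j.$$
Using (A.7) again,
$$I(A;W)=I(X;W)+I(A;W\mid X)\le\log M+C+C\theta\ell.\tag{A.8}$$

**Step 5: construction of $\Xi$.** Let $\pi$ be the law of $A$, and put
$$\mathcal Z(\alpha)=\int e^{-b|\alpha-\xi|^2}\,d\pi(\xi).$$
We use a bound of the type introduced by Haussler and Opper [10]; see also [14]:
$$I(A;W)\ge-\mathbb E\log\mathcal Z(A).\tag{A.9}$$

To prove it, let $p(w\mid\alpha)$ be the Gaussian density of $W$ given $A=\alpha$. The conditional law of $A$ given $W$ has nonnegative relative entropy with respect to the probability measure proportional to $p(W\mid\xi)^{1/2}d\pi(\xi)$. This gives
$$I(A;W)\ge-\mathbb E\log\int\Big(\frac{p(W\mid\xi)}{p(W\mid A)}\Big)^{1/2}d\pi(\xi).$$
Jensen's inequality in $W$, conditionally on $A$, now yields (A.9), because
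$$\int\big(p(w\mid\xi)\,p(w\mid\alpha)\big)^{1/2}dw=e^{-b|\alpha-\xi|^2}.$$

Given $(X,Y)$, draw $\Xi$ from the measure $\mathcal Z(A)^{-1}e^{-b|A-\xi|^2}d\pi(\xi)$. Put $V=\mathbb E|A-\Xi|^2$. The mean relative entropy of this measure with respect to $\pi$ equals $-bV-\mathbb E\log\mathcal Z(A)$, and it bounds $I(A;\Xi)$ from above. Therefore
$$I(X;\Xi)+bV\le I(A;W).\tag{A.10}$$
In particular $V<\infty$ and $I(X;\Xi)\le C\ell$.

**Step 6: the distance from $X$ to $\Xi$.** The triangle inequality would lose a term of order $\sqrt V$, which is too large. We estimate the cross term by integration by parts instead.

Let $m(\alpha)=\mathbb E[\Xi\mid A=\alpha]$. This function is smooth, and
$$\nabla m=2b\operatorname{Cov}(\Xi\mid A=\alpha)\ge0,\qquad\mathbb E\operatorname{tr}\nabla m(A)\le2bV.$$
The field $G=g-m\circ g$ satisfies $\mathbb E|G(Y)|^2\le V$ and $\mathbb E|\nabla G(Y)|<\infty$, so we may integrate by parts against $f_\tau$. By (A.4) and (A.6),
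$$\begin{aligned}\mathbb E[(X-A)\cdot(A-\Xi)]&=a\,\mathbb E[S\cdot G(Y)]=a\,\mathbb E\operatorname{div}G(Y)\\&=a\,\mathbb E\operatorname{tr}\big[(\operatorname{Id}-\nabla m(A))\nabla g(Y)\big]\\&\le Ca\ell+\frac{2a^2b}\tau V\le Ca\ell+\frac V2.\end{aligned}$$
Together with (A.5), this gives
$$\mathbb E|X-\Xi|^2-1\le Ca\ell+2V.$$
Multiplying by $b/2$ and using (A.8) and (A.10), we obtain (1.4). ∎

## Appendix B: Estimates for caps

**Lemma B.1.** *Let $B\subset S^N$ be a cap of volume $e^{-t}|S^N|$, where $t_0\le t\le N$ and $t_0$ is a sufficiently large universal constant. Let $\varphi$ be its angular radius and $\rho=\sin\varphi$.*

*(i) If $1\le L\le t$, $\Lambda=q(1+L/t)$, and $R$ is given by (2.2), then (4.2) holds.*

*(ii) If $1\le T\le ct$, then $r^2=\rho^2(1+2T/n)<1$. The cap $D$ of angular radius $\arcsin r$ satisfies $|D|\le e^{CT}|B|$.*

*Proof.* The substitution $\sin s=\rho\sin s'$ in $\int_0^\varphi\sin^ns\,ds$ gives $e^{-t}\le\rho^N$. Hence $\rho\ge1/e$ and $\cos^2\varphi\le2t/N$. Thus $u=n\cot\varphi$ satisfies $u^2\le CNt$.

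Let $s$ have density proportional to $\sin^ns$ on $(0,\varphi)$. Then $q=\mathbb E[n\cot s]\ge u$. Integration by parts gives
$$(1-1/n)\,\mathbb E[n^2\cot^2s]=uq+n.$$
Consequently $(1-2/n)q^2\le u^2+2n$, and
$$0\le q^2-u^2\le CN,\qquad q^2\le CNt.$$
It follows that $0\le\Lambda^2-u^2\le CNL$. Since
$$\frac{\rho^2}{R^2}=\frac{n^2+\Lambda^2}{n^2+u^2},$$
this proves (i).

For (ii), the identity $|S^n|\rho^n=qe^{-t}|S^N|$ gives
$$\rho^n\le C\sqrt t\,e^{-t}\le e^{-t/2}.$$
Thus $1-\rho^2\ge c't/N$. If $T\le ct$ with $c$ small, then $1-r^2\ge c't/(2N)$, and hence
$$\frac{P(D)}{|D|}\ge n\sqrt{1-r^2}\ge c''q.$$
As $P(D)\le e^TP(B)$, we obtain $|D|\le Ce^T|B|$. ∎
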